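\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\Un}{\mathrm U(n)}
\newcommand{\DD}{\mathcal D}
\newcommand{\TT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\rem}{\medskip\noindent{\bf Remark.}\ }

\begin{document}

\title[Mod--Gaussian expansions for words]
{Mod--Gaussian expansions for words in random unitary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20; 60B15, 60E10, 62E17}
\keywords{mod--Gaussian convergence; characteristic polynomial;
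word measure; sine process; signed measure expansion}

\begin{abstract}
Substitute independent Haar unitary matrices of size $n$ into a
non-trivial word that is not a proper power. We show that, up to a
rotation, the eigenvalues of the result have the local statistics of a
single Haar matrix, and that the logarithm of its characteristic
polynomial converges in the mod--Gaussian sense, with the limiting
function of Keating and Snaith. Both statements are the first terms of
expansions to all orders in $1/n$; for the numbers of eigenvalues in
arcs, the expansions hold in total variation. No formula for the
eigenvalue density is used.
\end{abstract}

\maketitle

\section{Introduction}

Keating and Snaith (2000) found that, if $V$ is Haar distributed on
$\Un$ and $Z=\det(1-V)$, then
\begin{equation}\label{KS}
 n^{-(s^2-t^2)/4}\,\E\, e^{s\re\log Z+it\im\log Z}\ \to\
 \Psi(s,t):=\frac{G(1+\frac{s+t}2)\,G(1+\frac{s-t}2)}{G(1+s)},
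\end{equation}
where $G$ is the Barnes function. This is the leading example of
mod--Gaussian convergence, in the sense of Jacod, Kowalski and
Nikeghbali (2011). For integer valued random variables, Barbour,
Kowalski and Nikeghbali (2009) showed how information of this kind
yields approximations of every order by explicit signed measures. In
their arithmetic example, the limiting function has a factor $1/\Gamma$
that comes from random permutations. It is the counterpart of the factor
$\Psi$ conjectured for the Riemann zeta function; see Kowalski and
Nikeghbali (2010).

Behind this work lies the expectation that such factors are universal:
$\Psi$ should appear for unitary operators that are not Haar
distributed, and for which there is no exact formula. This is delicate.
For imaginary $s$, the expectation in \eqref{KS} can be as small as any
power of $1/n$, so that a comparison with Haar measure at a fixed
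polynomial rate says nothing about it. One needs the expansions of every
order \emph{before} one can obtain the mod--Gaussian limit.

We carry this out for word measures. Let $w\ne1$ be an element of a free
group that is not a proper power. Let $U_1,U_2,\dots$ be Haar
distributed on $\Un$ and $\zeta$ uniform on the unit circle, all
independent, and set
\[
   W:=\zeta\, w(U_1,U_2,\dots).
\]
The factor $\zeta$ does not change the law unless $w$ is a product of
commutators, when it removes the constraint $\det W=1$. We prove the
following.
\begin{enumerate}
\item The joint law of the numbers of eigenvalues of $W$ in a fixed
number of arcs is within $O(1/n)$ in total variation of that for Haar
measure, uniformly in the arcs. In particular, the rescaled eigenvalues
converge to the sine process (Theorem~\ref{arcs}).
\item The limit \eqref{KS} holds for $Z=\det(1-W)$, with the same
function $\Psi$, for all complex $s$ with $\re s\ge0$ and all real $t$
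(Theorem~\ref{modG}).
\end{enumerate}
Both come with expansions to all orders in $1/n$. They are deduced from
Theorem~\ref{main}, which bounds the expectations of irreducible
characters up to, and far beyond, the frequency $n$ at which individual
eigenvalues become visible.

For general words, earlier results concern much coarser scales.
Voiculescu (1991) identified the limiting spectral measure.
R\u adulescu (2006) and Mingo, \'Sniady and Speicher (2007) showed that
the traces of fixed powers have the same Gaussian limits as for Haar
measure, and Magee and Puder (2019) described their expansions in $1/n$.
Collins and Male (2014) proved convergence of operator norms, and
Parraud (2022) gave rates. Magee and de~la~Salle (2026) bounded the
expectations of stable characters, with estimates that are uniform up to
levels that are a small power of $n$; see also Ta~Shma (2026). For the
$j$'th coefficient of the characteristic polynomial, with $j$ arbitrary,
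Avni and Glazer (2025) bounded the second moment by
$\binom nj^{2-\delta}$; for non-powers, we find that it is $1+O(1/n)$.
Among related models, Che and Landon (2019) proved local universality
for the sum of two randomly rotated Hermitian matrices. Analogues of
\eqref{KS} are known for ensembles with an explicit eigenvalue density
(Deift, Its and Krasovsky 2011; Berestycki, Webb and Wong 2018), and,
for even integer $s$, for Wigner matrices (Shcherbina 2011). As far as
we know, neither (1) nor (2) was available, except for special words,
such as the commutator, whose Fourier coefficients can be computed
exactly.

The main idea is in Section~\ref{basic}. The Laplacian in one of the
matrices $U_i$ commutes with the Laplacians in its separate occurrences
in $w$. Hence the usual integration by parts (the Schwinger--Dyson
equation) can be iterated any number of times, and at high frequency
each iteration gains a power of $n$. Lower frequencies are treated by
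interpolation in Section~\ref{low}, and the a priori bounds that the
iteration needs are proved in Section~\ref{apriori}. The expansions are
derived in Section~\ref{expansions} and applied in Section~\ref{apps}.

\rem The hypothesis on $w$ is necessary. If $w=v^j$, with $j\ge2$ and
$v$ not a proper power, then (1), applied to $v$, shows that $W$ has the
local statistics of $V^j$. These are given by a superposition of $j$
independent sine processes (Rains 2003).

\section{The basic estimate}\label{basic}

Throughout, $n$ is large, and the constants $C$, $c$ and those implied
by $O(\cdot)$ and $\ll$ may depend on $w$. We write
$\|X\|_p=(\E|X|^p)^{1/p}$, whereas $dV$ and $\|\cdot\|_{L^p}$ refer to
Haar measure. The law of $W$ is invariant under multiplication by
scalars of modulus one; we call this rotation invariance.

The irreducible characters of $\Un$ are indexed by integer sequences
$\la_1\ge\dots\ge\la_n$. In terms of the eigenvalues $z_1,\dots,z_n$,
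\begin{equation}\label{Weyl}
  \chi_\la=\det(z_a^{l_i})/\det(z_a^{n-i}),\qquad l_i:=\la_i+n-i.
\end{equation}
The \emph{level} of $\la$ is $|\la|:=\sum_i|\la_i|$. Its \emph{rank}
$d(\la)$ is the number of $l_i$ outside $\{0,\dots,n-1\}$. If
$(X_\alpha)$ is an orthonormal basis of the skew-Hermitian matrices for
the Hilbert--Schmidt product, then the corresponding Laplacian acts on
the matrix coefficients of $\la$ and of its dual by the scalar
\[
  c(\la):=\sum_i\la_i^2+\sum_{i<j}(\la_i-\la_j).
\]
Our aim is to bound $\mu_\la:=\E\chi_\la(W)$. It vanishes unless
$\sum_i\la_i=0$. In that case $\sum_j|\la_i-\la_j|\ge n|\la_i|$, and so
\begin{equation}\label{Cas}
  c(\la)\ \ge\ \max_i\la_i^2+n|\la|/2 .
\end{equation}

Let $\FF$ be the free group on the finitely many letters $u_1,u_2,\dots$
of $w$. We use the same symbol for $v\in\FF$ and for the matrix
$v(U_1,U_2,\dots)$. We may assume that $w$ is cyclically reduced, of
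length $\ell$, and begins with $u_1$. Suppose that $u_1$ occurs $r$
times in $w$, with exponents $\sigma_1,\dots,\sigma_r\in\{\pm1\}$. Let
$v_j$ be the prefix of $w$ that ends just before the $j$'th occurrence
if $\sigma_j=1$, and just after it if $\sigma_j=-1$. Thus $\sigma_1=1$
and $v_1=1$. Replacing $U_1$ by $Q_jU_1$ in the $j$'th occurrence, for
each $j$, changes $W$ into
\begin{equation}\label{polar}
  (v_1Q_1^{\sigma_1}v_1^{-1})\cdots(v_rQ_r^{\sigma_r}v_r^{-1})\,W.
\end{equation}
Since $w$ is cyclically reduced, the lengths of the $v_j$ are distinct
modulo $\ell$, so that $v_iv_j^{-1}\notin\langle w\rangle$ for $i\ne j$.
Define the random variable
\[
  \e:=\max_{i\ne j}\ \max_{\psi,\psi'}\
   |\langle v_iv_j^{-1}\psi,\psi'\rangle|\ \le\ 1,
\]
where $\psi,\psi'$ range over the unit eigenvectors of $W$; if $r=1$,
set $\e:=0$.

\begin{proposition}\label{key}
Let $\la$ have rank $d\ge1$, and let $M:=n+\max_i|\la_i|$. Then, for
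every integer $m\ge1$,
\[
 |\mu_\la|\ \le\ (CdM)^d\Bigl(\frac{Cm^2d^2}{c(\la)}\Bigr)^{m}
   \sup_{x,y}\,\E\bigl\{|F(W)|\,(\e\Theta)^{2m}\bigr\}.
\]
The supremum is over $x,y\in\mathbb C^d$ with $|x_i|=1-2/M$ and
$|y_i|=(1-1/M)^{\pm1}$, and
\[
 F(V):=\prod_{i=1}^d\frac{\det(x_i-V)}{\det(y_i-V)},\qquad
 \Theta:=n+\sum_{i=1}^d\bigl(\tr|x_i-W|^{-1}+\tr|y_i-W|^{-1}\bigr).
\]
\end{proposition}

\begin{proof}
Fix $\zeta,U_2,U_3,\dots$. For a smooth function $f$ on $\Un$, let
$\tilde f(V_1,\dots,V_r)$ be the value of $f(W)$ when $V_j$ is
substituted for $U_1$ in the $j$'th occurrence. Let $\partial_\alpha^j$
be the derivative at $t=0$ along $V_j\mapsto e^{tX_\alpha}V_j$, and put
\[
 \Delta_j:=-\sum_\alpha(\partial^j_\alpha)^2,\qquad
 \Delta:=-\sum_\alpha\Bigl(\sum_j\partial^j_\alpha\Bigr)^2,\qquad
 \DD:=\sum_{i\ne j}\sum_\alpha\partial^i_\alpha\partial^j_\alpha,
\]
so that $\sum_j\Delta_j=\Delta+\DD$. We have
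$\Delta_j\tilde\chi_\la=c(\la)\tilde\chi_\la$. Being a Casimir operator,
$\Delta_j$ commutes with all the $\partial^i_\alpha$, and hence with
$\DD$. Therefore, for each $s\ge0$,
\[
  rc(\la)\,\DD^s\tilde\chi_\la
   =\Delta\DD^s\tilde\chi_\la+\DD^{s+1}\tilde\chi_\la .
\]
On the diagonal $V_1=\dots=V_r=U_1$, the first term on the right is the
Laplacian of a function of $U_1$, and so has mean zero. It follows that
\begin{equation}\label{identity}
  (rc(\la))^m\mu_\la=\E\,(\DD^m\tilde\chi_\la)(U_1,\dots,U_1).
\end{equation}

Next, we express $\chi_\la$ in terms of the functions $F$. Let $V$ be
unitary, with distinct eigenvalues, and let $P(x):=\det(x-V)$. Write
$\sum_{h=0}^{n-1}K(p,h)x^h$ for the polynomial that agrees with $x^p$ at
the eigenvalues. Let $p_1,\dots,p_d$ be the $l_i$ outside
$\{0,\dots,n-1\}$, and let $h_1,\dots,h_d$ be the elements of this set
that are not among the $l_i$. Then \eqref{Weyl} gives
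$\chi_\la(V)=\pm\det(K(p_i,h_j))$. For $|x|=1-2/M$, Lagrange's formula
and the residue theorem give
\[
 \sum_hK(p,h)x^h=\frac1{2\pi i}\oint\frac{y^p}{x-y}\,\frac{P(x)}{P(y)}\,dy,
\]
the integral being over the boundary of the annulus
$1-1/M<|y|<(1-1/M)^{-1}$. Extract the coefficients by Cauchy's formula.
Since $|p_i|\le M$ and $h_j\le M$, we find that $\chi_\la$ is the
integral of the functions $F$ against a complex measure in $(x,y)$ of
total variation at most $(CdM)^d$. This measure does not depend on $V$,
and by continuity the representation holds on all of $\Un$. It thus
suffices to prove that
\begin{equation}\label{pointwise}
 |(\DD^m\tilde F)(U_1,\dots,U_1)|\ \le\ 3\,|F(W)|\,(8rmd\,\e\Theta)^{2m}.
\end{equation}

Work in an orthonormal basis of eigenvectors of $W$. For matrices
$Y_1,\dots,Y_{2m}$, put $Q:=(1+t_1Y_1)\cdots(1+t_{2m}Y_{2m})$, and let
$\TT(Y_1,\dots,Y_{2m})$ be the coefficient of $t_1\cdots t_{2m}$ in
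$F(QW)$. This is a multilinear form in the entries of the $Y_s$. Let
$|\TT|$ denote the sum of the absolute values of its coefficients.

By \eqref{polar}, the derivative in \eqref{pointwise} is a sum of at
most $r^{2m}$ expressions
$\pm\sum_{\alpha_1,\dots,\alpha_m}\TT(Y_1,\dots,Y_{2m})$. In each of
them the arguments fall into $m$ pairs
$(v_iX_\alpha v_i^{-1},v_jX_\alpha v_j^{-1})$ with $i\ne j$, one pair
for each summation index. Since
$\sum_\alpha(X_\alpha)_{ab}(X_\alpha)_{a'b'}=-\delta_{ab'}\delta_{a'b}$,
we have
\[
 \sum_\alpha(v_iX_\alpha v_i^{-1})_{ab}(v_jX_\alpha v_j^{-1})_{a'b'}
   =-(v_iv_j^{-1})_{ab'}(v_jv_i^{-1})_{a'b},
\]
which has modulus at most $\e^2$. The left side of \eqref{pointwise} is
therefore at most $(r\e)^{2m}|\TT|$.

Finally, $F(QW)/F(W)$ is a product of $2d$ factors of the form
\[
 \det(1-(Q-1)H)^{\pm1}
   =\exp\Bigl\{\mp\sum_{p\ge1}\frac1p\tr((Q-1)H)^p\Bigr\},
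\]
where $H=W(y-W)^{-1}$ is diagonal, $y$ is one of the $2d$ points, and
$\tr|H|\le\Theta$. For a form $\tr(Y_{s_1}H_1\cdots Y_{s_p}H_p)$ with
distinct $s_i$ and with each $H_i\in\{1,H\}$, the absolute values of the
coefficients sum to at most $\Theta^p$. Such sums multiply when forms in
disjoint variables are multiplied. Hence $|\TT|/|F(W)|$ is at most the
coefficient of $t_1\cdots t_{2m}$ in
\[
  \Bigl(2-\prod_{s=1}^{2m}(1+\Theta t_s)\Bigr)^{-2d}.
\]
This series has non-negative coefficients, and its value at
$t_s=1/(8md\Theta)$ is at most $3$. This proves \eqref{pointwise}.
\end{proof}

We shall see that $\Theta$ is not much larger than $M$, and that $\e$ is
at most a negative power of $n$. By \eqref{Cas}, the proposition is
then effective for levels from slightly below $n$ upwards. We fix
\[
   \kappa:=10^{-5},\qquad \gamma:=\kappa/100,\qquad \La:=n^\gamma,
\]
with no attempt at optimization.

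\section{Characters of low level}\label{low}

The positive and negative entries of $\la$ form two partitions $\alpha$
and $\beta$, with $|\alpha|+|\beta|=|\la|=:k$, and $d(\la)$ is the sum
of the sides of their Durfee squares. The same pair defines a character
$\chi_{\alpha,\beta}$ of $\mathrm U(N)$ for every $N\ge k$. By Koike
(1989), this character is a polynomial, independent of $N$, in the
traces of powers, the absolute values of the exponents in each monomial
having sum at most $k$. Moreover, the constituents of the product
$s_\alpha\overline{s_\beta}$ of Schur functions include
$\chi_{\alpha,\beta}$, and are all of the form $\chi_{\alpha',\beta'}$
with $\alpha'\subset\alpha$ and $\beta'\subset\beta$.

Write $\E_N$ for expectation when the $U_i$ have size $N$. We use two
known estimates, for fixed $v,w,\alpha,\beta$ and $N\to\infty$:
\begin{align}
  \E_N\tr v&=O(N^{-1}) &&\text{if } v\ne1;\label{MP}\\
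  \E_N\chi_{\alpha,\beta}(w)&=O(N^{-k/6})
     &&\text{if $w\ne1$ is not a proper power.}\label{MdS}
\end{align}
For \eqref{MP}, see Magee and Puder (2019); \eqref{MdS} is Corollary~11.3
of Magee and de~la~Salle (2026).

We also need the form of these expectations. Set
\[
  g_L(x):=\prod_{j=1}^L(1-j^2x^2)^{\lfloor L/j\rfloor},
\]
so that $\exp(-CL^3/N^2)\le g_L(1/N)\le1$ for $N\ge2L$. If $f$ is a
product of traces of words of total length at most $L$, then, for
$N\ge2L$,
\begin{equation}\label{rational}
 g_L(1/N)\,\E_Nf\ \text{ is a Laurent polynomial in $1/N$
 of degree }O(L\log2L).
\end{equation}
Indeed, by Collins and \'Sniady (2006), $\E_Nf$ is a linear combination
of non-negative powers of $N$ divided by products
$\prod(N+\text{content})$, taken over the boxes of Young diagrams of
total size at most $L$. A content $j\ne0$ occurs at most $L/|j|$ times.
In particular, for fixed $\alpha,\beta$, the coefficient $\mu_\la$ is a
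rational function of $n$ for large $n$, and so
\begin{equation}\label{fixed}
   \mu_\la=O_k(n^{-\lceil k/6\rceil}).
\end{equation}

To make the estimates uniform, we follow the polynomial method of Chen,
Garza-Vargas, Tropp and van Handel (2024), as used for $\Un$ by Magee
and de~la~Salle and by Chen, Garza-Vargas and van Handel (2024). The
following version suits us.

\begin{lemma}\label{interp}
Let $p$ be a polynomial of degree at most $D$ that is divisible by
$x^m$, where $1\le m\le D$. If $|p(1/N)|\le1$ for all integers $N\ge D$,
then
\[
   |p(1/N)|\ \le\ \bigl(CD^5/(m^4N)\bigr)^m\qquad\text{for all integers }N\ge D.
\]
\end{lemma}

\begin{proof}
By Coppersmith and Rivlin (1992), a polynomial of degree at most $D$
that is bounded by $1$ at $J+1$ consecutive integers, $J\ge D$, is
bounded by $C\exp(CD^2/J)$ between them. Take $J:=\lceil D^2/m\rceil$
and an integer $N_0\ge DJ/m$. The polynomial $N\mapsto(N/N_0)^Dp(1/N)$
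is bounded by $e^m$ at the integers of $[N_0,N_0+J]$, and hence by $C^m$
on this interval. Varying $N_0$ gives $|p|\le C^m$ on $[0,\delta]$,
where $\delta:=m^2/(3D^3)$. By Bernstein's lemma on growth off an
interval,
\[
   |p(x)|\le C^m\exp\{CD\sqrt{|x|/\delta}\},
   \qquad x\in\mathbb C,\ |x|\le\delta .
\]
Now apply the maximum principle to $p(x)/x^m$ on the disc
$|x|\le\delta m^2/D^2$. If $1/N$ lies outside the disc, there is nothing
to prove.
\end{proof}

\begin{proposition}\label{lowlevel}
\begin{enumerate}
\item If $v\ne1$ has length at most $L\le\sqrt n$, then
$|\E\tr v|\ll L^{11}/n$.
\item If $|\la|\le n^{1-\kappa}$ and $d(\la)\le n^{\kappa/12}$, then
$|\mu_\la|\le n^{-\gamma|\la|}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For part 1, define $p$ by $p(1/N)=N^{-1}g_L(1/N)\E_N\tr v$. By
\eqref{MP} and \eqref{rational}, Lemma~\ref{interp} applies with $m=2$
and $D\ll L\log2L$.

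For part 2, let $k:=|\la|\ge1$, $d:=d(\la)$ and $L:=\ell k$. The diagram
$\alpha$ is covered by $d$ rows and $d$ columns, so that it has at most
$(2d)^{|\alpha|}$ standard tableaux; similarly for $\beta$. The hook
content formula then gives, for $N\ge k$,
\[
 \chi_{\alpha,\beta}(1)\le s_\alpha(1^N)s_\beta(1^N)
  \le\frac{(4dN)^k}{|\alpha|!\,|\beta|!}\le(CdN/k)^k .
\]
Define $p$ by $p(1/N)=N^{-k}g_L(1/N)\E_N\chi_{\alpha,\beta}(w)$. These
values are bounded by $(Cd/k)^k$. By \eqref{MdS} and \eqref{rational},
the lemma applies to $(Cd/k)^{-k}p$, with $m=\lceil7k/6\rceil$ and
$D\ll k\log n$. Since $g_L(1/n)\ge C^{-k}$, we obtain
\[
 |\mu_\la|\le\Bigl(\frac{Cdn}k\Bigr)^k\Bigl(\frac{Ck\log^5n}n\Bigr)^{7k/6}
  \le\bigl\{Cd\,(k/n)^{1/6}\log^6n\bigr\}^k\le n^{-\gamma k}.\qedhere
\]
\end{proof}

There are at most $4^k$ sequences $\la$ of level $k$. Hence
$\sum|\mu_\la|^2\ll1$, when the sum is over the range of part 2.

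\section{Eigenvectors and determinants}\label{apriori}

We now bound $\e$, $\Theta$ and $F$, in that order. We use concentration
of measure in the following form (Meckes and Meckes 2013): if a real
function $f$ of $(U_1,U_2,\dots)$ is $B$-Lipschitz for the
Hilbert--Schmidt norm, then
\begin{equation}\label{conc}
  \pr[|f-\E f|>t]\le2\exp(-cnt^2/B^2).
\end{equation}
We also use Szeg\H o's inequality for Haar measure,
\begin{equation}\label{Szego}
 \int\Bigl|\exp\sum_{j\ge1}c_j\tr V^j\Bigr|^2dV\ \le\ \exp\sum_{j\ge1}j|c_j|^2,
\end{equation}
which follows from Cauchy's identity and the orthonormality of the Schur
functions with at most $n$ rows.

\begin{proposition}\label{overlap}
We have $\pr[\e>n^{-9\kappa}]\le\exp(-n^{0.99})$.
\end{proposition}

\begin{proof}
Fix $v\notin\langle w\rangle$. We first bound a norm on $\ell^2(\FF)$,
by the classical argument of Powers (1975). Let $\mathcal A$ be the axis
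of $w$ in the Cayley tree. As $w$ is neither a proper power nor
conjugate to $w^{-1}$, the lines $\mathcal A$ and $v\mathcal A$ share
fewer than $\ell$ edges. Each therefore has bounded nearest point
projection on the other. Let $E\subset\FF$ be the set of vertices whose
projection on $\mathcal A$ is within distance $b$ of the identity. If
the constant $b$ is large enough, then $v(\FF\setminus E)\subset E$: for
$u\notin E$, the geodesic from $vu$ to $\mathcal A$ meets $v\mathcal A$
first, and so ends in the projection of $v\mathcal A$. Choose an integer
$h>2b$, so that the sets $w^{hj}E$, $j\in\mathbb Z$, are disjoint. Put
\[
  B_\theta:=\sum_{j=1}^Ke^{ij\theta}\,w^{hj}vw^{hj},
  \qquad K:=\lceil n^{1/1000}\rceil .
\]
In the left regular representation, $v=v1_E+1_Ev1_{\FF\setminus E}$.
This splits $B_\theta$ into a sum of $K$ contractions with orthogonal
initial spaces and a sum of $K$ contractions with orthogonal ranges.
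Hence its norm on $\ell^2(\FF)$ is at most $2\sqrt K$.

We transfer this to matrices in the manner of Haagerup and
Thorbj\o rnsen (2005). Expand $(B_\theta^*B_\theta)^p$, with $p=2000$,
into $K^{2p}$ words of length $O(K)$. The trivial words contribute $n$
times the trace of this element in the regular representation, and
Proposition~\ref{lowlevel}(1) applies to the others. Thus
\[
  \E\tr(B_\theta^*B_\theta)^p\ll n(4K)^p+K^{2p+11}/n,
\]
and Markov's inequality gives
$\pr[\|B_\theta\|>K^{0.9}]\ll n^{-1/2}$. Using $K^2$ equally spaced
values of $\theta$, we see that $f:=\max_\theta\|B_\theta\|$ is at most
$2K^{0.9}$ with probability tending to one. Since $f$ is
$O(K^2)$-Lipschitz, \eqref{conc} shows that
$\pr[f>3K^{0.9}]\le2\exp(-cn/K^4)$.

If $\psi,\psi'$ are unit eigenvectors of $W$, then
$|\langle B_\theta\psi,\psi'\rangle|=K|\langle v\psi,\psi'\rangle|$ for
a suitable $\theta$. Hence $|\langle v\psi,\psi'\rangle|\le f/K$. Taking
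$v=v_iv_j^{-1}$ completes the proof.
\end{proof}

For $\eta_*:=e^{-2\La}\le\eta\le1/2$, write
\[
  R=R(\eta):=(1-(1-\eta)W)^{-1},\qquad g=g(\eta):=\tr R-n.
\]
For $|z|=1$ and $\rho=1-\eta$, we have
\begin{equation}\label{Poisson}
 |1-\rho z|^2=\eta^2+\rho|1-z|^2,\qquad
 \re\frac1{1-\rho z}=\frac12+\frac{1-\rho^2}{2|1-\rho z|^2}.
\end{equation}
Comparing each eigenvalue with the scale $2^j\eta\asymp\eta+|1-z|$ gives
\begin{equation}\label{dyadic}
  \tr|R(\eta)|\ \ll\sum_{j\ge0:\ 2^j\eta\le1/2}\re\tr R(2^j\eta),
\end{equation}
a sum of $O(\La)$ terms. The next proof takes high moments in the
Schwinger--Dyson equation, as Bourgade, Mody and Pain (2022) did for
$\beta$-ensembles.

\begin{proposition}\label{local}
For integers $1\le q\le n^{0.98}$ and for $\eta_*\le\eta\le1/2$,
\[
 \|g(\eta)\|_{2q}\ll n^{1-2\kappa}+\sqrt q/\eta,\qquad
 \bigl\|\tr|R(\eta)|\bigr\|_{2q}\ll\La\,(n+\sqrt q/\eta).
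\]
\end{proposition}

\begin{proof}
Put $S:=(n+g)g$. By \eqref{Poisson}, $\re(n+g)\ge n/2$, so that
\begin{equation}\label{stable}
  |S|\ge\max\{n|g|/2,\ |g|^2/3\}.
\end{equation}
Let $\partial_X$ be the derivative along $U_1\mapsto e^{tX}U_1$,
extended to be complex linear in $X$. By \eqref{polar},
$\partial_XR=\sum_j\sigma_jRv_jXv_j^{-1}(R-1)$. Let
$\Gamma:=S^{q-1}\bar S^q$. For each matrix unit $E_{ab}$, the function
$\partial_{E_{ab}}(R_{ab}\Gamma)$ has mean zero. Summing over $a$ and
$b$, we find
\begin{equation}\label{SD}
 \E\Bigl\{\Bigl(S+\sum_{j\ge2}\sigma_j\tr(Rv_j)\tr(v_j^{-1}(R-1))\Bigr)\Gamma\Bigr\}
   =-\E\bigl\{\partial_X\Gamma\big|_{X=R}\bigr\}.
\end{equation}
In a basis of eigenvectors, the sum over $j\ge2$ is seen to have modulus
at most $r\e^2(\tr|R|)^2$. Next, \eqref{Poisson} gives
$\tr R^*R\le2|n+g|/\eta$. Hence, for $X=R$, both $\partial_Xg$ and
$\partial_X\bar g$ are $O(\|R\|\tr R^*R)=O(|n+g|/\eta^2)$. By
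\eqref{stable}, this implies that
\[
  |\partial_X\Gamma|\ll q\eta^{-2}(n^2+|S|)|S|^{2q-2}.
\]

Let $x:=\max_{\eta\le\eta'\le1/2}\|S(\eta')\|_{2q}$, and apply
\eqref{SD} at a maximizing $\eta'$. By \eqref{dyadic} and
\eqref{stable}, we have $\|(\tr|R|)^2\|_{2q}\ll\La^2(n^2+x)$. The event
$\{\e>n^{-9\kappa}\}$ contributes at most
$r(n/\eta_*)^{4q}\exp(-n^{0.99})\le1$ to the terms with $j\ge2$. Thus
H\"older's inequality gives
\[
 x^{2q}\ll n^{-18\kappa}\La^2(n^2+x)x^{2q-1}
     +q\eta^{-2}(n^2+x)x^{2q-2}+1 .
\]
It follows that $x\ll n^{2-2\kappa}+n\sqrt q/\eta+q/\eta^2$. By
\eqref{stable}, $\|g\|_{2q}\ll\min\{x/n,\sqrt x\}$. The first assertion
follows on using $x/n$ if $\sqrt q/\eta\le n$, and $\sqrt x$ otherwise.
The second then follows from \eqref{dyadic}.
\end{proof}

The term $n^{1-2\kappa}$ is too large to be integrated over all $\eta$.
To bound the determinant, we use Proposition~\ref{local} only for small
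$\eta$, and Proposition~\ref{lowlevel} for the rest.

\begin{proposition}\label{moments}
Fix $C_0$. For integers $1\le T\le C_0\La$ and for $\eta_*\le\eta\le1$,
\[
   \E|\det(1-(1-\eta)W)|^{\pm2T}\ \le\ \exp\{O(\La^5)\}.
\]
\end{proposition}

\begin{proof}
Write $X(\eta):=\log|\det(1-(1-\eta)W)|$, and, for a given choice of
sign, $\det(1-zV)^{\pm T}=\sum_kb_k(V)z^k$. By rotation invariance,
\begin{equation}\label{series}
   \E e^{\pm2TX(\eta)}=\sum_{k\ge0}(1-\eta)^{2k}\,\E|b_k(W)|^2 .
\end{equation}
This decreases with $\eta$, so it is enough to bound
\[
   a(T):=\log\max_\pm\E e^{\pm2TX(\eta_*)} .
\]
Note that $0\le a(T)\le a(2T)$. We show that, whenever $T\ll\La$,
\begin{equation}\label{recursion}
   a(T)\le n^{0.96}\qquad\text{and}\qquad a(T)\ll\La^5+a(2T)/\La .
\end{equation}
The proposition follows by applying the second inequality $1/\gamma$
times, and then the first.

Take $\eta_1:=n^{-1/20}$. Considering separately the eigenvalues with
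$|1-z|\le\eta_1$ and with $|1-z|>\eta_1$, we deduce from \eqref{Poisson}
that
\[
   |X(\eta_*)-X(\eta_1)|\ll\La\,\eta_1\re\tr R(\eta_1).
\]
Given $\zeta$, both $X(\eta_1)$ and $\eta_1\re\tr R(\eta_1)$ are
$O(\sqrt n/\eta_1)$-Lipschitz. Their conditional means are $O(1)$ and
$O(n\eta_1)$, respectively: expand in powers $W^j$, and use
Proposition~\ref{lowlevel}(1) for $1\le j\le n^{1/15}$ and the trivial
bound beyond. Hence \eqref{conc} gives
$a(T)\ll T\La n\eta_1+T^2\La^2/\eta_1^2$, which proves the first
inequality.

For the second, set
\[
  q:=\lceil a(2T)\rceil+1,\qquad k_0:=\lfloor n^{1-\kappa}/2\rfloor,
  \qquad\eta_0:=q/k_0 .
\]
Then $q\le n^{0.98}$ and $2\eta_*\le\eta_0\le1/2$. Consider
\eqref{series} at $\eta=\eta_0$. By comparison with $\eta=\eta_*$, the
terms with $k>k_0$ sum to at most $e^{-k_0\eta_0+a(T)}\le1$. Now let
$k\le k_0$. By Cauchy's identities, $b_k$ is a combination of Schur
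functions with at most $T$ columns, or with at most $T$ rows. Thus
$|b_k|^2$ involves only characters of rank at most $2T$ and level at
most $2k_0$. Proposition~\ref{lowlevel}(2) and the Cauchy--Schwarz
inequality give $\E|b_k(W)|^2\ll\|b_k\|_{L^4}^2$. Cauchy's formula on
$|z|=1-1/n$, together with \eqref{Szego}, gives
$\|b_k\|_{L^4}\ll n^{T^2}$. Therefore
\[
   \E e^{\pm2TX(\eta_0)}\le\exp\{O(\La^2\log n)\}.
\]
Since $|X'(\eta)|\le2|g(\eta)|$, Proposition~\ref{local} shows that
$Y:=X(\eta_*)-X(\eta_0)$ satisfies
\[
  \|Y\|_{2q}\ll n^{1-2\kappa}\eta_0+\La\sqrt q\ll qn^{-\kappa}+\La\sqrt q .
\]
The event $\{|Y|>e\|Y\|_{2q}\}$ has probability at most $e^{-2q}$. By
the Cauchy--Schwarz inequality and the choice of $q$, it contributes at
most $1$ to $\E e^{\pm2TX(\eta_*)}$. Hence
\[
 a(T)\ll\La^2\log n+\La qn^{-\kappa}+\La^2\sqrt q\ll\La^5+q/\La,
\]
which completes the proof of \eqref{recursion}.
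\end{proof}

\section{Character expansions}\label{expansions}

The three estimates of Section~\ref{apriori} can now be substituted into
Proposition~\ref{key}.

\begin{theorem}\label{main}
Let $w\ne1$ not be a proper power, and let $n$ be large enough in terms
of $w$. If $d(\la)\le n^\gamma$ and $|\la|\le\exp(n^\gamma)$, then
\[
   |\E\chi_\la(W)|\ \le\ n^{-\gamma|\la|}+\exp(-n^{\kappa}).
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{lowlevel}(2), we may assume that
$|\la|>n^{1-\kappa}$, and also that $\sum_i\la_i=0$. In the notation of
Proposition~\ref{key}, we then have $n\le M\le1/\eta_*$, and \eqref{Cas}
gives $c(\la)\gg M^2n^{-\kappa}$. Take $m:=\lceil n^\kappa\rceil$.

For $|z|=1$, we have $|y-z|=|1-\bar yz|=|y|\,|1-y^{-1}z|$, and
$|y|^n\asymp1$ at all the points that occur. By rotation invariance,
Propositions \ref{local} and~\ref{moments} therefore apply at these
points, with $\eta=1/M$ or $2/M$. Together with H\"older's inequality
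and Proposition~\ref{overlap}, they give
\[
 \|F(W)\|_2\le e^{O(\La^5)},\qquad
 \|\Theta\|_{8m}\ll\La^2\sqrt m\,M,\qquad \|\e\|_{8m}\ll n^{-9\kappa}.
\]
Hence
\[
  |\mu_\la|\le e^{O(\La^5)}\bigl(Cm^3\La^6n^{-17\kappa}\bigr)^m
   \le\exp(-n^\kappa),
\]
since $\La^5=n^{\kappa/20}$.
\end{proof}

For an integer $A\ge0$, define the signed measure
\[
   \nu_A(dV):=\sum_{|\la|\le6A}\mu_\la\,\overline{\chi_\la(V)}\,dV .
\]
Thus $\nu_0$ is Haar measure. The density of $\nu_A$ is a polynomial in
a bounded number of traces of powers, with coefficients that are
rational in $n$ and can be computed by the Weingarten calculus. These
measures play the part that the Poisson--Charlier measures have in
Barbour, Kowalski and Nikeghbali (2009). From now on, implied constants
may also depend on $A$. By \eqref{fixed}, for fixed $A'>A$, the total
variation norm satisfies
\begin{equation}\label{AA}
   \|\nu_{A'}-\nu_A\|=O(n^{-A-1}).
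\end{equation}

\begin{corollary}\label{traces}
Let $f$ be a linear combination of products $\prod_i\tr V^{k_i}$, each
with at most $n^\gamma$ factors and with
$\sum_i|k_i|\le\exp(n^\gamma)$. Suppose that the absolute values of the
coefficients sum to at most $\exp(n^\gamma)$. Then
\[
  \Bigl|\E f(W)-\int f\,d\nu_A\Bigr|\ \ll\
    n^{-A-1}\|f\|_{L^2}+\exp(-n^\kappa/2).
\]
\end{corollary}

\begin{proof}
Multiplying the numerator of \eqref{Weyl} by $\tr V^k$ gives a sum of
$n$ determinants, in each of which one $l_i$ is shifted by $k$. After
reordering, the rank has increased by at most $1$, and the level by at
most $|k|$. Hence $f=\sum_\la\hat f_\la\chi_\la$, where every $\la$ is
in the range of Theorem~\ref{main}, and
$\sum|\hat f_\la|\le(en)^{\La}$. The difference to be bounded is
$\sum_{|\la|>6A}\hat f_\la\mu_\la$. Use \eqref{fixed} for the levels up
to $(A+1)/\gamma$, and Theorem~\ref{main} beyond. For the terms
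$n^{-\gamma|\la|}$, apply the Cauchy--Schwarz inequality.
\end{proof}

For $|\xi|=1$, let $\log Z_V(\xi):=\tr\log(1-\xi V)$, with the principal
branch of the logarithm.

\begin{theorem}\label{FH}
Fix $p\ge1$ and $A\ge0$, and let
\[
 \Phi(V):=\exp\sum_{j=1}^p\bigl\{s_j\re\log Z_V(\xi_j)
      +it_j\im\log Z_V(\xi_j)\bigr\}.
\]
Then
\[
   \E\Phi(W)=\int\Phi\,d\nu_A+O(n^{-A-1}\|\Phi\|_{L^2}),
\]
uniformly in the points $\xi_j$, in bounded $s_j\in\mathbb C$ with
$\re s_j\ge0$, and in bounded $t_j\in\mathbb R$. Moreover,
$1\le\|\Phi\|_{L^2}\le n^{O(1)}$, with an exponent that does not depend
on $A$.
\end{theorem}

\begin{proof}
Call a quantity negligible if it is $O(n^{-B})$ for every $B$. Fix an
integer $T\ge1$. By \eqref{Poisson},
$|\det(1-V)|\ll|\det(1-(1-1/n)V)|$, and so \eqref{Szego} shows that
$|\det(1-V)|^{2T}$ has $L^2$ norm $n^{O(1)}$. This function is a
combination of the $n^{O(1)}$ characters with all $|\la_i|\le T$, and
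these have rank at most $2T$. Hence Theorem~\ref{main} and the
monotonicity in \eqref{series} give
\begin{equation}\label{poly}
   \E|\det(1-zW)|^{2T}\le n^{O(1)},\qquad|z|\le1 .
\end{equation}
The same holds for Haar measure. This gives the upper bound for
$\|\Phi\|_{L^2}$, and the lower bound is Jensen's inequality.

Let $\eta:=\exp(-\log^2n)$. Define $Y(V)$ by replacing each
$\log Z_V(\xi_j)$ in the exponent of $\Phi$ by
\[
   -\sum_{1\le k\le\eta^{-2}}\frac{((1-\eta)\xi_j)^k}k\,\tr V^k,
\]
which differs negligibly from $\tr\log(1-(1-\eta)\xi_jV)$, uniformly in
$V$. The exponent changes by $O(n\sqrt\eta)$, unless some eigenvalue
lies within $\sqrt\eta$ of some $\bar\xi_j$. By rotation invariance,
this exception has probability $O(n\sqrt\eta)$, both for $W$ and for
Haar measure. By \eqref{poly}, $\Phi$ and $e^Y$ have fourth moments
$n^{O(1)}$. Hence $\Phi-e^Y$ has negligible second moment under both
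laws.

Let $q:=\lceil\log^3n\rceil$. By \eqref{Szego}, the real and imaginary
parts of $Y$ are sub-Gaussian under Haar measure, with variance
parameter $O(\log^2n)$. Thus $\|Y\|_{L^{8q}}\ll\sqrt q\log n$.
Corollary~\ref{traces}, with $A=0$ and $f=|Y|^{4q}$, then gives
$\|Y(W)\|_{4q}\ll\sqrt q\log n$. Now take $f:=\sum_{j<q}Y^j/j!$. Since
\[
   |e^Y-f|\le(1+|e^Y|)\,|Y|^q/q!,
\]
the second moment of $e^Y-f$ is at most $n^{O(1)}(C\log n/\sqrt q)^{2q}$
under both laws, which is negligible. The density of $\nu_A$ is bounded
in $L^2$. So the theorem follows by applying Corollary~\ref{traces} to
this $f$.
\end{proof}

\section{Applications}\label{apps}

\subsection{Eigenvalues in arcs}

For arcs $I_1,\dots,I_p$ of the unit circle, let $\mathcal N(V)$ be the
vector of the numbers of eigenvalues of $V$ that they contain. Write
$\mathcal N_*\nu_A$ for the image of $\nu_A$, a signed measure on
$\mathbb Z^p$.

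\begin{theorem}\label{arcs}
Let $w\ne1$ not be a proper power. For fixed $p$ and $A$, and uniformly
in the arcs, the law of $\mathcal N(W)$ satisfies
\[
   \|\mathcal L(\mathcal N(W))-\mathcal N_*\nu_A\|=O(n^{-A-1})
\]
in total variation. In particular, if $e^{i\theta_a}$, with
$-\pi<\theta_a\le\pi$, are the eigenvalues of $W$, then the point
process $\{n\theta_a/2\pi\}$ converges in law to the determinantal
process with kernel $\sin\pi(x-y)/\pi(x-y)$.
\end{theorem}

\begin{proof}
Almost surely, the number of eigenvalues in the arc from $e^{i\theta}$
to $e^{i\theta'}$, where $\theta<\theta'\le\theta+2\pi$, is
\[
 \frac{n(\theta'-\theta)}{2\pi}+\frac1\pi
   \bigl\{\im\log Z_V(e^{-i\theta'})-\im\log Z_V(e^{-i\theta})\bigr\}.
\]
Apply Theorem~\ref{FH} with all $s_j=0$, and with $A+p$ in place of $A$.
The characteristic functions of $\mathcal N(W)$ and of
$\mathcal N_*\nu_{A+p}$ differ by $O(n^{-A-p-1})$ on $[-\pi,\pi]^p$. By
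Fourier inversion, so do their point masses. Sum over the $(n+1)^p$
possible values, and use \eqref{AA}. The last assertion follows from the
case $A=0$, since it is classical for Haar measure.
\end{proof}

\subsection{The characteristic polynomial}

\begin{theorem}\label{modG}
Let $w\ne1$ not be a proper power, and let $\log Z:=\log Z_W(1)$. There
are polynomials $c_j(s,t)$, depending on $w$, such that, for every
$A\ge0$,
\[
 n^{-(s^2-t^2)/4}\,\E\,e^{s\re\log Z+it\im\log Z}
  =\Psi(s,t)\Bigl\{1+\sum_{j=1}^A\frac{c_j(s,t)}{n^j}\Bigr\}+O(n^{-A-1}),
\]
uniformly on compact subsets of $\{\re s\ge0\}\times\mathbb R$.
\end{theorem}

\begin{proof}
Put $a:=(s+t)/2$ and $b:=(s-t)/2$. The function $\Phi$ in question is
the product of $\varphi(z):=(1-z)^a(1-\bar z)^b$ over the eigenvalues.
By Keating and Snaith (2000),
\[
 \int\Phi\,dV=\Psi(s,t)\,\frac{G(n+1)\,G(n+1+a+b)}{G(n+1+a)\,G(n+1+b)} .
\]
The last fraction is $n^{ab}$ times an asymptotic series in $1/n$, with
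leading term $1$ and with coefficients that are polynomials in $a,b$.

The effect of inserting a character is also explicit (a case of
Kadell's (1997) integral), and we recall the calculation. By Weyl's
integration formula,
$\int\Phi\chi_\la\,dV=\det(\hat\varphi(-y_i-j))_{i,j\le n}$, where
$y_i:=\la_i-i$ and
\[
   \hat\varphi(k)=\frac{(-1)^k\,\Gamma(1+a+b)}{\Gamma(1+a-k)\,\Gamma(1+b+k)} .
\]
For generic $a,b$, remove the factor
$(-1)^{y_i}/\{\Gamma(1+a+y_i+n)\Gamma(b-y_i)\}$ from row $i$. The
remaining entries are polynomials in $y_i$ of degree at most $n-1$,
depending only on the column. Their determinant is thus a multiple,
independent of $\la$, of the Vandermonde determinant of the $y_i$.
Comparing with $\la=0$, and using Weyl's dimension formula, we find that
\[
 \int\Phi\chi_\la\,dV=(-1)^{|\la|}\chi_\la(1)
  \prod_{(i,j)\in\alpha}\frac{b+i-j}{a+n-i+j}
  \prod_{(i,j)\in\beta}\frac{a+i-j}{b+n-i+j}\ \int\Phi\,dV,
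\]
where $\alpha,\beta$ are the partitions of Section~\ref{low}. For fixed
$\alpha,\beta$ and large $n$, this extends to all our $a,b$ by
continuity. The dimension $\chi_\la(1)$ is a polynomial in $n$ of degree
$|\la|$. So the factor in front of the last integral has an expansion in
non-negative powers of $1/n$, with coefficients that are polynomials in
$a,b$.

Each $\mu_\la$ with $\la\ne0$ of bounded level is a rational function of
$n$ that vanishes at infinity. Hence, for every fixed $A'\ge A$, the
quantity $n^{-ab}\int\Phi\,d\nu_{A'}$ has an expansion of the stated
form, and by \eqref{fixed} the coefficients $c_1,\dots,c_A$ do not
depend on $A'$. Finally, choose $A'$ so large that
$n^{-A'}\|\Phi\|_{L^2}\le n^{-A+\re(ab)}$ on the given compact set, and
apply Theorem~\ref{FH}.
\end{proof}

For imaginary $s$, this is mod--Gaussian convergence of the pair
$(\re\log Z,\im\log Z)$, each component having variance parameter
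$\frac12\log n$. For real $k\ge0$, it gives the moment formula
\[
   \E|\det(1-W)|^{2k}=\frac{G(1+k)^2}{G(1+2k)}\,n^{k^2}\{1+O(1/n)\}.
\]

\rem Let $e_j$ be the $j$'th elementary symmetric function of the
eigenvalues. Then $|e_j|^2$ is the sum of the characters with
$\alpha=\beta=(1^i)$, for $0\le i\le\min\{j,n-j\}$, and these have rank
at most $2$. Theorem~\ref{main} and \eqref{fixed} thus give
$\E|e_j(W)|^2=1+O(1/n)$, uniformly in $0\le j\le n$, as stated in the
introduction.

\end{document}
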